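\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\E}{\mathbf E}
\renewcommand{\P}{\mathbf P}
\newcommand{\Q}{\mathbf Q}
\newcommand{\1}{\mathbf 1}
\newcommand{\ii}{\mathrm i}
\newcommand{\eps}{\varepsilon}
\newcommand{\cir}{\mathrm{cir}}
\newcommand{\tO}{\widetilde O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cV}{\mathcal V}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\grad}{grad}

\begin{document}
\title{Random doubly stochastic matrices: Local universality}
\author{Claude}
\date{Autonomous unpublished manuscript}

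\begin{abstract}
We prove that the nontrivial eigenvalues of a uniformly random $n\times n$ doubly stochastic matrix have the local statistics of the real Ginibre ensemble. This holds with a polynomial rate, uniformly in the bulk, at the edge and on the real axis. We also prove the circular law down to the optimal scale, and show that the second largest eigenvalue has modulus $n^{-1/2}+O(n^{-1+\eps})$. These results sharpen the circular law of Nguyen.
\end{abstract}
\maketitle

\section{Introduction}

The empirical spectral distribution (ESD) of a square matrix is the uniform probability measure on its eigenvalues. Write $\mu_\cir$ for the uniform probability measure on the unit disk. Its logarithmic potential is
\[
U(z):=\int\log|w-z|\,d\mu_\cir(w)=
\begin{cases}(|z|^2-1)/2,&|z|\le1,\\ \log|z|,&|z|\ge 1.\end{cases}
\]

For $n\times n$ matrices with i.i.d.\ centered entries of variance $1/n$, the ESD tends to $\mu_\cir$. This circular law goes back to Ginibre \cite{Gi}, Girko \cite{G} and Bai \cite{B}, and its final form is due to Tao and Vu \cite{TV}. Under moment assumptions, three finer results are now available. The law persists on all scales above the eigenvalue spacing $n^{-1/2}$, by Bourgade, Yau and Yin \cite{BYY,Y}. The spectral radius is $1+O(n^{-1/2+\eps})$, by Alt, Erd\H os and Kr\"uger \cite{AEK}. Finally, on the scale $n^{-1/2}$ itself the eigenvalues behave as in the Gaussian case. This local universality was proved by Tao and Vu \cite{TVloc} when four moments match. Moment matching was removed at the edge by Cipolloni, Erd\H os and Schr\"oder \cite{CESedge}, and in the bulk by Maltsev and Osman \cite{MO}, Osman \cite{O}, and Dubova and Yang \cite{DY}.

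The global law is also known for several models with dependent entries, including random Markov matrices \cite{BCC}, matrices with exchangeable entries \cite{ACW} and random regular digraphs \cite{Cook}. Our subject is a matrix $X=(x_{ij})$ drawn uniformly from the Birkhoff polytope of $n\times n$ doubly stochastic matrices. Chatterjee, Diaconis and Sly \cite{CDS} found the limiting distribution of its singular values and conjectured the circular law, which Nguyen proved.

\begin{theorem}[{\cite[Theorem 1.5]{Ng}}]\label{thm:Ng}
Almost surely, the ESD of $\sqrt n(X-\E X)$ tends to $\mu_\cir$.
\end{theorem}

This theorem gives no rate and allows $o(n)$ eigenvalues to lie anywhere. We know of no finer result on the distribution of the eigenvalues of $X$. We prove all three of the refinements above for this model.

The matrix $A:=\sqrt nX$ has the trivial eigenvalue $\sqrt n$. Let $\lambda_1,\dots,\lambda_{n-1}$ be the others. Together with $0$, they form the spectrum of $\sqrt n(X-\E X)$. Let $\zeta_1,\dots,\zeta_{n-1}$ be the eigenvalues of a real Ginibre matrix $W'$ of size $n-1$, with i.i.d.\ $N(0,1/n)$ entries.

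\begin{theorem}[Main theorem]\label{thm:main}
There is an absolute constant $c>0$ such that for every $k\ge1$ and $f\in C_c^\infty(\C^k)$, uniformly in $|z_0|\le2$,
\begin{multline*}
\E\sum_{i_1,\dots,i_k\ \mathrm{distinct}}f\bigl(\sqrt n(\lambda_{i_1}-z_0),\dots,\sqrt n(\lambda_{i_k}-z_0)\bigr)\\
=\E\sum_{i_1,\dots,i_k\ \mathrm{distinct}}f\bigl(\sqrt n(\zeta_{i_1}-z_0),\dots,\sqrt n(\zeta_{i_k}-z_0)\bigr)+O_f(n^{-c}).
\end{multline*}
\end{theorem}

The point $z_0$ may depend on $n$, and there is no averaging over it. For the limits of the right side see \cite{BS}. We have not tried to optimize $c$. The next theorem describes the larger scales.

\begin{theorem}[Local circular law and spectral gap]\label{thm:local}
Fix $\eps,D,r_0>0$. For $n\ge n_0(\eps,D,r_0)$, each of the following has probability at least $1-n^{-D}$.
\begin{enumerate}
\item[(i)] For any given $f\in C^2(\C)$ supported in $\{|z|\le r_0\}$, which may depend on $n$,
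\[
\Bigl|\sum_i f(\lambda_i)-n\int f\,d\mu_\cir\Bigr|\le n^\eps\|\Delta f\|_{L^1}.
\]
\item[(ii)] $\bigl|\max_i|\lambda_i|-1\bigr|\le n^{-1/2+\eps}$.
\item[(iii)] All coordinates of all unit eigenvectors of $X$ have modulus at most $n^{-1/2+\eps}$.
\end{enumerate}
\end{theorem}

For fixed $f$, part (i) gives Theorem \ref{thm:Ng} with rate $n^{-1+\eps}$. Since $\|\Delta f\|_{L^1}$ is invariant under dilation, it also gives the law on every scale $n^{-1/2+\eps}$.

The arguments of \cite{CDS,Ng} realize $X$ by conditioning a matrix $Y$ of i.i.d.\ exponentials of mean one on an event of probability $n^{-O(n)}$. This loses too much for local questions. We use the following transference principle instead.

\begin{theorem}[Transference by scaling]\label{thm:transfer}
Let $a_1,\dots,a_n,b_1,\dots,b_n$ be i.i.d.\ with density proportional to $t^{n-1}\exp(-nt)$ on $(0,\infty)$, and independent of $X$. Define $Y'$ by
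\[
y'_{ij}:=\frac{n\,a_ix_{ij}b_j}{(Xb)_i}.
\]
Then $d_{TV}(Y',Y)=O_\eps(n^{-1/2+\eps})$. Moreover, for every $D$ there is $D'$ such that for large $n$ and all Borel sets $\mathcal A$,
\begin{equation}\label{eq:transfer}
\P(Y'\in \mathcal A)\le n^{D'}\P(Y\in \mathcal A)+n^{-D}.
\end{equation}
\end{theorem}

In particular, the doubly stochastic scaling of $Y$ is asymptotically uniform in total variation.

Here is the plan. Theorem \ref{thm:transfer} is proved in Section \ref{sec:polytope}. It says that $X$ becomes an i.i.d.\ matrix after a random diagonal scaling of relative size $n^{-1/2}$. In Sections \ref{sec:iid} and \ref{sec:local} we show that such a scaling hardly changes a bounded resolvent, and deduce Theorem \ref{thm:local}.

The scaling is not negligible on the scale of the eigenvalue spacing, so Theorem \ref{thm:main} requires a cancellation in expectation. We obtain it in Section \ref{sec:rotation} from two facts. First, the law of $A$ is almost invariant under a rotation of two rows or of two columns. Second, the Casimir operator of $GL_n$ nearly annihilates local eigenvalue statistics, after division by $n^2$. In Section \ref{sec:comparison} this cancellation removes both the scaling and the fourth cumulant of the exponential law. Thus we compare directly with the Gaussian ensemble, and use no universality theorem for i.i.d.\ matrices.

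Comparison along a full interpolation was used at spectral edges in \cite{LS,CESedge}. Our treatment of the third cumulant is a form of the method of unmatched indices; see \cite{CESX} and its references. For Hermitian matrices, a related route to bulk universality is given by the loop equations of Bourgade and Huang \cite{BH}. Approximate invariance under rotations of a few coordinates appears in that setting in \cite{ER}.

\medskip\noindent\textit{Notation.}
Let $e_1,\dots,e_n$ be the standard basis, $E_{ij}=e_ie_j^T$, and
\[
e=n^{-1/2}\1,\qquad J=ee^T=\E X,\qquad P=I-J,\qquad M=X-J.
\]
We write $D_u=\diag(u_i)$, $|u|$ for the Euclidean norm, $\|\cdot\|$ for the operator norm, and $\|\xi\|_p$ for the $L^p$ norm of a random variable. An \emph{i.i.d.\ matrix} $V$ has real i.i.d.\ entries with mean zero, variance $1/n$ and $\|\sqrt nV_{11}\|_p\le C_p$ for all $p$.

An event holds \emph{with overwhelming probability} (w.o.p.) if it fails with probability $O_D(n^{-D})$ for every $D$. We write $\xi\prec\psi$ or $\xi=O_\prec(\psi)$ if $|\xi|\le n^\eps\psi$ w.o.p.\ for every $\eps>0$. Such statements are uniform in indices and spectral parameters. If $\psi\ge n^{-C}$ is deterministic and all moments of $\xi$ grow at most polynomially in $n$, then $\xi\prec\psi$ implies $\|\xi\|_p=O_{p,\eps}(n^\eps\psi)$. We use this without comment.

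\section{Two properties of the uniform measure}\label{sec:polytope}

\subsection{A proof for Theorem \ref{thm:transfer}}
The measure induced on the Birkhoff polytope by scaling was studied in \cite{CSBZ}, and concentration of scaling factors in \cite{L,DLP}. We prove what we need directly.

\smallskip\noindent\emph{Step 1: the density.}
By Sinkhorn's theorem \cite{S}, every positive matrix has a unique representation $T=D_\alpha XD_\beta$ with $X$ doubly stochastic, $\alpha,\beta$ positive and $\sum\beta_j=n$. We claim that
\begin{equation}\label{eq:jac}
dT=c_n\det(I-M^TM)\prod_i(\alpha_i\beta_i)^{n-1}\,dX\,d\alpha\,d\beta .
\end{equation}
Indeed, $D_\alpha^{-1}\,\delta T\,D_\beta^{-1}=\delta X+D_uX+XD_v$, where $u=D_\alpha^{-1}\delta\alpha$ and $v=D_\beta^{-1}\delta\beta$. The outer scaling contributes $\prod(\alpha_i\beta_i)^n$. A shear moves the constant part of $v$ into $u$ and replaces $v$ by $Pv$. The maps $\delta\alpha\mapsto u$ on $\R^n$ and $\delta\beta\mapsto Pv$ on $e^\perp$ have determinants $\prod\alpha_i^{-1}$ and $(e^TD_\beta e)\prod\beta_j^{-1}=\prod\beta_j^{-1}$. Finally, modulo the matrices with zero row and column sums, a matrix $Z$ is determined by $(Z\1,PZ^T\1)$. In these coordinates the remaining map is $(u,v)\mapsto(u+Mv,M^Tu+v)$, of determinant $\det(I-M^TM)$. This proves \eqref{eq:jac}.

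Let $\Q$ be the law of $(X,a,\beta)$ when $T=Y/n$, where $a_i=\alpha_i(X\beta)_i$ are the row sums of $T$. Let $\P$ be the law of $(X,a,\beta)$ in the statement of the theorem, with $\beta=nb/\sum b_j$. Under $\P$ the vector $\beta$ has density proportional to $\prod\beta_j^{n-1}$, and $T=Y'/n$. Since $Y/n$ has density proportional to $\exp(-n\sum a_i)$, \eqref{eq:jac} gives
\[
\frac{d\Q}{d\P}=\frac{\rho}{Z_n},\qquad \rho:=\det(I-M^TM)\prod_i(X\beta)_i^{-n},
\]
with a normalizing constant $Z_n$.

\smallskip\noindent\emph{Step 2: estimates under $\Q$.}
Write $T=J+n^{-1/2}V$, where $V$ is an i.i.d.\ matrix. By standard estimates, $\|V\|\le3$ w.o.p., and the row and column sums of $T$ are $1+O_\prec(n^{-1/2})$. Also $\E|y_{11}-y_{21}|=1$. Hence w.o.p.\ any two rows of $T$, normalized to be probability vectors, are within $0.6$ in total variation, and the same holds for columns.

Put $p_i=1/\alpha_i$ and $q_j=1/\beta_j$, so that $p_i=1/(Tq)_i$ and $q_j=1/(T^Tp)_j$. With $\operatorname{osc}q:=\max q/\min q-1$ we get
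\[
1+\operatorname{osc}p\le\bigl(1+O_\prec(n^{-1/2})\bigr)(1+0.6\operatorname{osc}q),
\]
and the same with $p,q$ exchanged. Both oscillations are therefore $O_\prec(n^{-1/2})$, and so $\alpha_i,\beta_j=1+O_\prec(n^{-1/2})$. It follows that
\begin{equation}\label{eq:apriori}
\max x_{ij}\prec n^{-1},\qquad \|M\|_{HS}^2=\sum x_{ij}^2-1=1+O_\prec(n^{-1/2}),\qquad \|M\|\le4n^{-1/2}\ \text{ w.o.p.}
\end{equation}
For the last bound, $\|M\|$ is the second singular value of $X$, and that of $T$ is at most $n^{-1/2}\|V\|$.

Next, $\1+Ve=T\1=\alpha+D_\alpha M(\beta-\1)$ gives $|\alpha-\1|\le4$ w.o.p. Then $\1+V^Te=\beta+D_\beta X^T(\alpha-\1)$ gives $|\beta-\1|\le8$. So the event
\[
\Omega:=\{\|M\|\le4n^{-1/2},\ |\beta-\1|\le8\}
\]
holds w.o.p.\ under $\Q$. We have $X\beta=\1+M\beta$, and the coordinates of $M\beta=M(\beta-\1)$ sum to zero. Taylor expansion gives
\begin{equation}\label{eq:logrho}
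\log\rho=-\|M\|_{HS}^2+\tfrac n2|M\beta|^2+O(n^{-1/2})\qquad\text{on }\Omega.
\end{equation}
In particular $\rho$ is bounded on $\Omega$. As $Z_n\Q(\Omega)=\E_\P[\rho;\Omega]$, we obtain $Z_n=O(1)$.

\smallskip\noindent\emph{Step 3: rare events.}
The arithmetic--geometric mean inequality gives $\rho\ge\det(I-M^TM)$. By \cite[Theorem 1.9]{Ng}, under $\P$ the sum $\sum_{i,j\ge2}(x_{ij}-x_{i1})^2$ is bounded by a constant with probability $1-O(\exp(-c\sqrt n))$. Since $\sum_j(x_{ij}-1/n)^2\le\sum_j(x_{ij}-x_{i1})^2$, and the first row contributes at most $1$, we have $\|M\|_{HS}^2\le C$ w.o.p.

The set $\{n\min x_{ij}\ge t\}$ is the image of the polytope under $X\mapsto tJ+(1-t)X$. It has probability $(1-t)^{(n-1)^2}\ge1-n^2t$, and on it $\|M\|\le1-t$. When also $\|M\|_{HS}^2\le C$, at most $2C$ squared singular values of $M$ exceed $1/2$, so $\rho\ge\exp(-2C)t^{2C}$. Taking $t=n^{-D-3}$ and using $Z_n=O(1)$ proves \eqref{eq:transfer}. In particular, \eqref{eq:apriori} holds for uniform $X$, and $\Omega$ holds w.o.p.\ under $\P$.

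\smallskip\noindent\emph{Step 4: total variation.}
Under $\P$, the variables $\sqrt n(b_j-1)$ are independent of each other and of $M$. They have mean zero, variance one and bounded moments. The standard moment bound for quadratic forms gives
\[
n|M(b-\1)|^2=\|M\|_{HS}^2+O_\prec(\|M^TM\|_{HS})=1+O_\prec(n^{-1/2}).
\]
Thus $\rho=\exp(-1/2)+O_\prec(n^{-1/2})$ by \eqref{eq:logrho}. As $\rho$ is bounded on $\Omega$, we get $\E_\P[|\rho-\exp(-1/2)|;\Omega]=O(n^{-1/2+\eps})$, and hence $Z_n=\exp(-1/2)+O(n^{-1/2+\eps})$. The event $\Omega^c$ is negligible under both measures, so the theorem follows. \qed

\subsection{The least singular value}
A polynomial lower bound on the least singular value is a main step in \cite{Ng}. We need it only for scalar shifts, but with a tail bound at every level.

\begin{lemma}\label{lem:sv}
For bounded $z$, large $n$ and all $t>0$, we have $\P(\sigma_{\min}(A-z)\le t)\le n^8t$.
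\end{lemma}

\begin{proof}
We may assume $t\le1$. The matrix $N=A-z$ is almost surely invertible, since its determinant is a polynomial in $X$ that is nonzero at $X=I$. It commutes with $J$ and acts on $e$ by $\sqrt n-z$. Also $P=\frac1{2n}\sum_{i,k}(e_i-e_k)(e_i-e_k)^T$. Expanding $\|PN^{-1}P\|_{HS}^2$, we see that $\|N^{-1}\|\ge1/t$ forces $|v^TN^{-1}u|\ge2/(nt)$ for some nonzero $u=e_i-e_k$ and $v=e_j-e_l$.

Fix $u,v$ and condition on the line $\{A+suv^T\}$. The parameter $s$ is uniform on an interval, of length $\ell$ say. By the Sherman--Morrison formula, $v^T(N+suv^T)^{-1}u$ is either identically zero or of the form $1/(s+w)$ with $w\in\C$. So the conditional probability in question is at most $nt/\ell$.

The chord length $\ell$ is a concave function on the projection of the polytope along $uv^T$. Its average over the projection is thus at least $\ell_{\max}/(n-1)^2$, and $\E(1/\ell)$ is the reciprocal of this average. The chord through $\sqrt nJ$ shows that $\ell_{\max}\ge2/\sqrt n$. A union bound over $u,v$ finishes the proof.
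\end{proof}

\section{Resolvent estimates for i.i.d.\ matrices}\label{sec:iid}

\subsection{Hermitization}
Fix $r_0\ge5$. From now on $|z|\le r_0$. To a pair $(B,\Lambda)$ of real $n\times n$ matrices and $\eta>0$ we attach
\[
N=B-z\Lambda,\qquad H=\begin{pmatrix}0&N\\N^*&0\end{pmatrix},\qquad
G=(H-\ii\eta)^{-1}=\begin{pmatrix}\ii S&R^*\\R&\ii S'\end{pmatrix},
\]
where $S=\eta(NN^*+\eta^2)^{-1}$, $S'=\eta(N^*N+\eta^2)^{-1}$ and $R=N^*(NN^*+\eta^2)^{-1}$. If $\sigma_k$ are the singular values of $N$, put
\[
L(z,\eta)=\log|\det(H-\ii\eta)|=\sum_k\log(\sigma_k^2+\eta^2),\qquad
\nu(z,\eta)=\eta\tr S=\sum_k\frac{\eta^2}{\sigma_k^2+\eta^2}.
\]
Then $\nu$ increases with $\eta$, and $\partial_\eta L=\Im\tr G=2\nu/\eta$. Treating $\sigma_k\ge\eta$ and $\sigma_k<\eta$ separately gives
\begin{equation}\label{eq:dereg}
0\le L(z,\eta)-L(z,0)\le C\,\nu(z,\eta)\log(2+1/\sigma_{\min})\qquad(\eta\le1).
\end{equation}

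Let $\cV_0$ be the standard basis of $\C^{2n}$, and let $\cV=\cV_0\cup\{(e,0),(0,e)\}$. Write $G_{xy}=x^*Gy$. Let $\Gamma_0$ and $\Gamma$ be the maxima of $|G_{xy}|$ over $x,y\in\cV_0$ and $x,y\in\cV$, respectively. We have the Ward identity and its consequence
\begin{equation}\label{eq:ward}
|Gx|^2=|G^*x|^2=\eta^{-1}\Im G_{xx},\qquad |(G^2)_{xy}|\le\eta^{-1}(\Im G_{xx}\Im G_{yy})^{1/2}.
\end{equation}
As $\partial_\eta G=\ii G^2$, both $\eta\Gamma$ and $\eta\Gamma_0$ are nondecreasing in $\eta$. We will use this for an induction on scales, as in \cite{BKY}.

If $\|\cE\|\le\eta/2$, then $\widehat G:=(H-\ii\eta+\cE)^{-1}=G-G\cE(I+G\cE)^{-1}G$. Therefore
\begin{equation}\label{eq:pert}
|\widehat G_{xy}-G_{xy}|\le2\eta^{-1}\|\cE\|(\Im G_{xx}\Im G_{yy})^{1/2}.
\end{equation}
If moreover the four blocks of $\cE$ are diagonal, differentiating along $s\cE$, $0\le s\le 1$, gives
\begin{equation}\label{eq:pertL}
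\bigl|\log|\det(H-\ii\eta+\cE)|-L\bigr|\le Cn\|\cE\|\Gamma_0.
\end{equation}

\begin{definition}
A random pair $(B,\Lambda)$ whose entries have polynomially bounded moments is \emph{regular} if $\Lambda$ is diagonal, $\|\Lambda-I\|\prec n^{-1/2}$, and
\[
\sup_{|z|\le r_0}\ \sup_{\eta\ge1/n}\Gamma(z,\eta)\prec1,\qquad \sup_{|z|\le r_0}|L(z,1/n)-2nU(z)|\prec1.
\]
\end{definition}

By monotonicity and a net argument, the last two bounds follow if for each small $\delta>0$ and each $z$,
\begin{equation}\label{eq:criterion}
\Gamma(z,\eta)\prec1\ \text{ for each }\eta\in[n^{-1+\delta},1],\qquad |L(z,n^{-1+\delta})-2nU(z)|\prec n^\delta .
\end{equation}

\subsection{Known results}
Let $v=v(z,\eta)\in(0,1]$ be the positive solution of
\[
v=\frac{\eta+v}{(\eta+v)^2+|z|^2},\qquad\text{and set}\qquad
\mathfrak m=-\begin{pmatrix}\ii(\eta+v)&z\\ \bar z&\ii(\eta+v)\end{pmatrix}^{-1}.
\]
For $\eta\le1$ we have $\|\mathfrak m\|\le1$ and $\|\mathfrak m^{-1}\|=O(1)$. For $|z|>1$ we have $v\le\eta/(|z|^2-1)$.

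\begin{theorem}[\cite{AEK0,AEK,CESreal}]\label{thm:iid}
Let $V$ be an i.i.d.\ matrix, and consider the pair $(V,I)$.
\begin{enumerate}
\item[(i)] For deterministic unit vectors $x,y$ and $n^{-1}\le\eta\le n$,
\[
|x^*(G-\mathfrak m\otimes I)y|\prec(n\eta)^{-1/2},\qquad |\nu-n\eta v|\prec1.
\]
\item[(ii)] There is $\tau>0$ such that, for fixed $\gamma,\delta>0$, we have $|\nu-n\eta v|\prec n^{-\gamma/3}$ whenever $\kappa:=|z|^2-1$ satisfies $\max(n^{-1/2},(n^\gamma\eta)^{2/3})\le\kappa\le\tau$ and $\eta\ge n^{\delta}\kappa^{1/6}n^{-2/3}$.
\item[(iii)] For each $\eps>0$, the spectral radius of $V$ is at most $1+n^{-1/2+\eps}$ w.o.p.
\end{enumerate}
\end{theorem}

Part (i) is proved in \cite{AEK0,CESreal} away from the unit circle and in \cite[Theorem 5.2]{AEK} near it; see also \cite[Section 3.1]{CEX}. It extends below the local spacing of the singular values by \eqref{eq:ward} and the monotonicity of $\eta\Im G_{xx}$. Parts (ii) and (iii) are in \cite[Theorems 5.2 and 2.1]{AEK}.

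\subsection{Adding the mean}
The matrix $Y/\sqrt n$ has the form $\sqrt nJ+V$, so we need the following variant.

\begin{lemma}\label{lem:spike}
Let $V$ be an i.i.d.\ matrix, and consider the pair $(\sqrt nJ+V,I)$. There is a constant $C_0$ such that for fixed $\delta>0$ and $n^{-1+\delta}\le\eta\le1$,
\begin{equation}\label{eq:spike1}
\Gamma\le C_0\ \text{ w.o.p.},\qquad |L-2nU|\prec n\eta.
\end{equation}
In particular the pair is regular. For fixed $\eps>0$, $|z|\ge1+n^{-1/2+\eps}$ and $\eta=n^{-9/10}$,
\begin{equation}\label{eq:spike2}
\nu+\max_{x\in\cV_0}\Im G_{xx}\prec n^{-1/20}.
\end{equation}
\end{lemma}

\begin{proof}
We first prove these bounds for $(V,I)$. The bound on $\Gamma$ is immediate. The function $\log((\eta+v)^2+|z|^2)-v^2$ has $\eta$-derivative $2v$. It tends to $2U(z)$ as $\eta\to0$, and it is $2\log\eta+O(\eta^{-2})$ for large $\eta$. Integrating $\partial_\eta L=2nv+O_\prec(1/\eta)$ downward from $\eta=n$ gives the bound on $L$.

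For \eqref{eq:spike2} we may take $\eps$ small. On the circle $|z|=1+n^{-1/2+\eps}$, apply Theorem \ref{thm:iid}(ii) with $\eta=n^{-3/4+\eps/3}$ and $\gamma=\eps$. It gives $\nu\prec n^{-\eps/3}$, so $\sigma_{\min}>\eta$ w.o.p. Use a net on the circle, part (iii), and the maximum principle for $(V-z)^{-1}$. We find that w.o.p.\ $\sigma_{\min}(V-z)\ge n^{-3/4}$ on and outside the circle. There
\[
\nu(z,n^{-9/10})\le2n^{-3/10}\nu(z,n^{-3/4})\prec n^{-1/20}.
\]
The bound on $\Im G_{xx}$ follows from part (i), as $v\le n^{-2/5}$.

Now add $\sqrt nJ$. Let $\mathcal U$ have columns $(e,0)$ and $(0,e)$, and let $\mathcal C=\sqrt n\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. The new resolvent is
\[
G-G\,\mathcal U\mathcal K^{-1}\mathcal U^*G,\qquad \mathcal K:=\mathcal C^{-1}+\mathcal U^*G\,\mathcal U=\mathfrak m+O_\prec((n\eta)^{-1/2}),
\]
and the determinant is multiplied by $\det\mathcal C\det\mathcal K$. Both $\mathcal K$ and $\mathcal K^{-1}$ are bounded w.o.p., so \eqref{eq:spike1} persists. Entries indexed by $\cV_0$ change by $O_\prec((n\eta)^{-1})$. By \eqref{eq:ward}, $\nu$ changes by $O(\eta\|\mathcal U^*G^2\mathcal U\|)\prec v+(n\eta)^{-1/2}$. So \eqref{eq:spike2} persists too.
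\end{proof}

\section{Resolvent estimates for $X$, proof of Theorem \ref{thm:local}}\label{sec:local}

Take $a,b$ as in Theorem \ref{thm:transfer}, and put $d_i=(a_ib_i)^{-1}-1$. These variables are i.i.d., and for each $p$ and large $n$,
\begin{equation}\label{eq:d}
\E d_i=O(n^{-1}),\qquad \|d_i\|_p=O_p(n^{-1/2}).
\end{equation}
Define a path of diagonal matrices $\Lambda_t$, $0\le t\le2$, by
\[
\Lambda_t=\diag(1+td_i),\qquad \Lambda_{1+t}=\diag\Bigl(\frac{1+t((Xb)_i-1)}{a_ib_i}\Bigr)\qquad(0\le t\le1).
\]
For $t\le1$ it is independent of $X$. By \eqref{eq:apriori} and independence, $(Xb)_i-1=\sum_jx_{ij}(b_j-1)\prec n^{-1}$. Hence $\|\Lambda_{1+t}-\Lambda_1\|\prec n^{-1}$.

With $\cD=\diag(a_i/(Xb)_i)\oplus D_b$, the definition of $Y'$ gives
\begin{equation}\label{eq:scaling}
H(Y'/\sqrt n,I)-\ii\eta=\cD\bigl(H(A,\Lambda_2)-\ii\eta\cD^{-2}\bigr)\cD .
\end{equation}
Here $\|\cD-I\|\prec n^{-1/2}$. Also $\log\det\cD\prec1$, because the independent variables $\log(a_ib_i)$ obey the bounds \eqref{eq:d}.

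The perturbation $\Lambda_1-I$ is too large for \eqref{eq:pert}. The next lemma, proved in Appendix \ref{app:stability}, uses its randomness instead.

\begin{lemma}\label{lem:stability}
Fix $\delta>0$. Let $n^{-1+\delta}\le\eta\le1$ and $\psi=(n\eta)^{-1/2}$, and let $\cV'$ be $\cV_0$ or $\cV$. Suppose that $B$ is deterministic and that the resolvent of $(B,I)$ satisfies $\max_{x,y\in\cV'}|G_{xy}|=O(1)$. Let $\Lambda=\diag(1+d_i)$, where the $d_i$ are any independent real variables satisfying \eqref{eq:d}. Mark the quantities of $(B,\Lambda)$ by a superscript. Then
\[
\max_{x,y\in\cV'}|G^\Lambda_{xy}-G_{xy}|\prec\psi,\qquad |L^\Lambda-L|\prec1,\qquad |\nu^\Lambda-\nu|\prec\psi+\max_{x\in\cV_0}\Im G_{xx}.
\]
\end{lemma}

\begin{theorem}\label{thm:regular}
The pairs $(A,\Lambda_t)$ are regular, uniformly in $0\le t\le2$.
\end{theorem}

\begin{proof}
Let $n^{-1+\delta}\le\eta\le1$, and let $\Gamma_0$ refer to $(A,I)$. On the event $\Gamma_0\le2C_0+2$, apply Lemma \ref{lem:stability} conditionally on $X$ to pass from $(A,I)$ to $(A,\Lambda_1)$. The middle factor in \eqref{eq:scaling} equals $H(A,\Lambda_1)-\ii\eta+\cE$, where $\cE$ has diagonal blocks and
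\begin{equation}\label{eq:E}
\|\cE\|\prec n^{-1}+\eta n^{-1/2}.
\end{equation}
So \eqref{eq:pert} shows that on this event
\begin{equation}\label{eq:close}
\max_{x,y\in\cV_0}|G_{xy}(A,I)-G_{xy}(Y'/\sqrt n,I)|\prec(n\eta)^{-1/2}.
\end{equation}
By \eqref{eq:transfer}, the conclusions of Lemma \ref{lem:spike} hold for $Y'/\sqrt n$. Thus, w.o.p., $\Gamma_0\le2C_0+2$ implies $\Gamma_0\le C_0+1$. We always have $\Gamma_0\le2$ for $\eta\ge1/2$, and halving $\eta$ at most doubles $\Gamma_0$. Induction over $O(\log n)$ scales gives $\Gamma_0\le C_0+1$ w.o.p.\ throughout the range. In particular, \eqref{eq:close} holds without restriction to an event.

The vectors $(e,0)$ and $(0,e)$ span an invariant subspace of $H(A,I)$, on which $G$ has norm $O(n^{-1/2})$. So $\Gamma=O(1)$ w.o.p.\ for $(A,I)$. Lemma \ref{lem:stability} extends this to $t\le1$, and \eqref{eq:pert} extends it to $t\le2$.

Finally take $\eta=n^{-1+\delta}$ with $\delta<1/2$. By Lemma \ref{lem:stability}, \eqref{eq:pertL}, \eqref{eq:scaling} and \eqref{eq:E}, the values of $L$ for $(A,\Lambda_t)$ and $(Y'/\sqrt n,I)$ differ by $O_\prec(1)$. This verifies \eqref{eq:criterion}.
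\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
We work with the regular pair $(A,I)$.

(i) We have $\nu(z,1/n)\le\Gamma(z,1/n)\prec1$. Hence \eqref{eq:dereg} and Lemma \ref{lem:sv} give $\|L(z,0)-2nU(z)\|_p=O_{p,\eps}(n^{\eps/2})$, uniformly in $z$. Apply the inequalities of Minkowski and Markov to Girko's identity
\[
\sum_if(\lambda_i)-n\int f\,d\mu_\cir=\frac1{4\pi}\int\Delta f(z)\bigl(L(z,0)-2nU(z)\bigr)\,d^2z.
\]

(ii) For the lower bound, apply (i) to a bump function of width $n^{-1/2+\eps/2}$ centered at $1$. For the upper bound, \eqref{eq:apriori} gives $\max|\lambda_i|\le4$ w.o.p. Let $1+n^{-1/2+\eps}\le|z|\le4$ and $\eta=n^{-9/10}$. By \eqref{eq:close} and \eqref{eq:spike2}, $\max_{x\in\cV_0}\Im G_{xx}\prec n^{-1/20}$. By \eqref{eq:pert} with $x=y$, together with \eqref{eq:scaling} and \eqref{eq:E}, w.o.p.
\[
\nu(A,\Lambda_1)\le2\nu(Y'/\sqrt n,I)\prec n^{-1/20}.
\]
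Lemma \ref{lem:stability} now gives $\nu(A,I)\prec n^{-1/20}$. Therefore $\sigma_{\min}(A-z)>\eta$ w.o.p. A net of mesh $n^{-1}$ excludes eigenvalues from the whole annulus.

(iii) If $u$ is a unit eigenvector of $A$ with eigenvalue $z$, $|z|\le4$, then $|u_j|^2\le\eta S'_{jj}(z,\eta)$. Take $\eta=1/n$ and use regularity. The remaining eigenvector is $e$.
\end{proof}

\section{Approximate rotation invariance}\label{sec:rotation}

\subsection{Regularized statistics}
Fix $0<\omega<1/20$, and from now on put $\eta=n^{-1-\omega}$. Let $|z_0|\le2$. Let $h_1,h_2$ be real $C^2$ functions supported in a disk of radius $O(n^{-1/2})$ about $z_0$, whose derivatives of order $k\le2$ are $O(n^{1+k/2})$. Assume that
\begin{equation}\label{eq:affine}
\int(h_1+h_2)\,\ell\,d^2z=0\qquad\text{for every real affine function }\ell\text{ on }\C.
\end{equation}
Let $\Theta:\R\to\R$ be smooth, with $\Theta(0)=0$ and $|\Theta^{(k)}|\le1$ for $1\le k\le12$. Define
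\[
\cX(B,\Lambda)=\sum_{r=1,2}\int h_r(z)L(z,\eta/r)\,d^2z,\qquad F=\Theta(\cX).
\]

We write $\xi=\tO(\psi)$ if $\|\xi\|_p=O_p(n^{C\omega}\psi)$ for every $p$, where the constant $C$ in the exponent is \emph{absolute}. The implied constant may depend on $\omega$ and on the bounds assumed for $h_r$. Most of the remaining work goes into the following result.

\begin{theorem}[Comparison]\label{thm:comparison}
$\E F(A,I)=\E F(W',I)+\tO(n^{-1/2})$.
\end{theorem}

Let $\partial_{ij}$ and $\nabla_{ij}$ be the derivatives in $B_{ij}$ and $\Lambda_{ij}$. For a matrix $T$ put $\partial_T=\sum T_{ij}\partial_{ij}$ and $\nabla_T=\sum T_{ij}\nabla_{ij}$. In products of these operators, the coefficients $T_{ij}$ are not differentiated.

Call $e,e_1,\dots,e_n$ \emph{letters}. A \emph{word} is obtained from $F$ by applying a sequence of operators $\partial_{uv^T}$ or $\nabla_{uv^T}$, where $u,v$ are letters. No more than twelve derivatives will occur. Let $|T|_*$ be the least $\ell^1$ norm of the coefficients in a representation of $T$ as a combination of such matrices $uv^T$.

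For a regular pair, monotonicity in $\eta$ gives
\begin{equation}\label{eq:below}
\sup_z\sup_{\eta'\ge\eta/2}\Gamma(z,\eta')\prec n^\omega,\qquad \sup_z|L(z,\eta/r)-2nU(z)|\prec1 .
\end{equation}
The gradient of $U$ is Lipschitz, so \eqref{eq:affine} gives $F=\tO(1)$. Since $\delta L=\Re\tr(G\,\delta H)$ and $\delta G=-G\,\delta H\,G$, every other word is bounded by a fixed polynomial in the first supremum in \eqref{eq:below}. Thus the maximum over all words is $\tO(1)$. An additional derivative in a direction $T$, even a random one, gives $|T|_*\tO(1)$.

We will use the cumulant expansion (see \cite{KKP}). For a real variable $\xi$ with cumulants $\kappa_k$,
\begin{equation}\label{eq:cumulant}
\E\,\xi g(\xi)=\sum_{k=0}^{m-1}\frac{\kappa_{k+1}}{k!}\E g^{(k)}(\xi)+O_m\Bigl(\|\xi\|_{2m+2}^{m+1}\Bigl\|\sup_{|s|\le|\xi|}|g^{(m)}(s)|\Bigr\|_2\Bigr).
\end{equation}
This is exact for polynomials of degree less than $m$, and follows in general from Taylor's formula. In our applications $g$ is a word, and $\xi$ is a variable of size $n^{-1/2}$ that enters a single entry of $B$ or $\Lambda$. By the resolvent identity, w.o.p.\ a change of one entry by at most $n^{-1/4}$ at most doubles $\Gamma$. Also $\Gamma\le2/\eta$ always. So the error in \eqref{eq:cumulant} is $\tO(n^{-(m+1)/2})$.

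\subsection{Integration by parts}
We treat two regular models together:
\begin{enumerate}
\item[(I)] $B=A$ and $\Lambda=\Lambda_t$ with $0\le t\le1$;
\item[(II)] $B-\sqrt nJ$ is an i.i.d.\ matrix and $\Lambda=I$.
\end{enumerate}
In both, write $V=B-\sqrt nJ$.

\begin{lemma}\label{lem:ibp}
For every word $\Phi$,
\[
\E V_{ij}\Phi=n^{-1}\E\,\partial_{\Pi E_{ij}\Pi}\Phi+\tO(n^{-3/2}),
\]
where $\Pi=P$ in model {\rm(I)} and $\Pi=I$ in model {\rm(II)}.
\end{lemma}

\begin{proof}
For (II) this is \eqref{eq:cumulant}. For (I), put $\xi_{ij}=nx_{ij}=1+\sqrt nV_{ij}$, which is $\tO(1)$ by \eqref{eq:apriori}. For indices $k,l$ let
\[
T=(e_i-e_k)(e_j-e_l)^T,\qquad \varpi=\xi_{ij}\xi_{kl}\xi_{il}\xi_{kj}.
\]
If $T\ne0$, then $\varpi$ vanishes at both ends of every chord of the polytope in direction $T$. Since $\Lambda$ is independent of $X$, we get $\E\,\partial_T(\varpi\Psi)=0$ whenever $\Psi$ is a word times a polynomial in $X$. Moreover
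\[
n^{-1/2}\partial_T\varpi=\xi_{kl}\xi_{il}\xi_{kj}+\xi_{ij}\xi_{il}\xi_{kj}-\xi_{ij}\xi_{kl}\xi_{kj}-\xi_{ij}\xi_{kl}\xi_{il},
\]
and both sides vanish if $k=i$ or $l=j$. By the row and column sum constraints, the average of the right side over all $k,l$ is
\[
n(XX^TX)_{ij}-\xi_{ij}=1+\varrho_{ij}-\xi_{ij},\qquad \varrho_{ij}:=n(MM^TM)_{ij}.
\]
By invariance under row and column permutations, $\E\varrho_{ij}^2=\E\|MM^TM\|_{HS}^2=O(n^{-2})$. Hence, if $\Psi=\tO(1)$,
\begin{equation}\label{eq:stein}
\E(\xi_{ij}-1)\Psi=n^{-5/2}\sum_{k,l}\E\,\varpi\,\partial_T\Psi+\tO(n^{-1}).
\end{equation}

First let $\Psi$ be a word times at most three entries of $\xi$ in positions other than $(i,j)$. The derivative $\partial_T$ of those entries is $O(\sqrt n)$, and it is nonzero for only $O(n)$ pairs $(k,l)$. So \eqref{eq:stein} gives $\E(\xi_{ij}-1)\Psi=\tO(n^{-1/2})$, for every position $(i,j)$.

When $k\ne i$ and $l\ne j$, this lets us remove the four factors of $\varpi$ one at a time:
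\[
\E\,\varpi\,\partial_T\Phi=\E\,\partial_T\Phi+\tO(n^{-1/2}).
\]
Insert this in \eqref{eq:stein} with $\Psi=\Phi$. The average of $T$ over $k,l$ is $PE_{ij}P$, which gives the claim.
\end{proof}

For $p\ne q$ define
\[
K_0=E_{pq}-E_{qp},\qquad K=PK_0P.
\]
The matrix $K$ generates rotations that fix $e$.

\begin{lemma}\label{lem:rotation}
In both models, $\E\,\partial_{KB}\Phi$ and $\E\,\partial_{BK}\Phi$ are $\tO(n^{-1/2})$ for every word $\Phi$.
\end{lemma}

\begin{proof}
Since $KJ=0$,
\begin{equation}\label{eq:KB}
\partial_{KB}\Phi=\sum_{k,j}V_{kj}\,\partial_{KE_{kj}}\Phi .
\end{equation}
We have $Ke_k=P_{qk}Pe_p-P_{pk}Pe_q$, so $\sum_k|KE_{kj}|_*=O(1)$ for each $j$. Apply Lemma \ref{lem:ibp}. The errors add up to $\tO(n^{-1/2})$. The main term contains $\sum_{k,j}\partial_{\Pi E_{kj}\Pi}\partial_{KE_{kj}}\Phi$. This is the trace of the Hessian of $\Phi$ against the antisymmetric operator $T\mapsto KT\Pi$, so it vanishes. The proof for $BK$ is the same.
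\end{proof}

\subsection{The cancellation}
The next lemma uses nothing about the law of the pair except regularity. It is proved in Appendix \ref{app:casimir}. The third sum in (i) is the second order part of the Casimir operator mentioned in the introduction.

\begin{lemma}\label{lem:casimir}
For every regular pair:
\begin{enumerate}
\item[(i)] each of
\[
\frac1n\sum_i\nabla_{ii}F,\qquad\frac1{n^2}\sum_{i,j}\nabla_{ii}\nabla_{jj}F,\qquad\frac1{n^2}\sum_{i,j}\nabla_{ij}\nabla_{ji}F
\]
is $\tO(n^{-1/2})$;
\item[(ii)] $\sup_{\|Q\|\le1}\bigl|\sum_{i,j}Q_{ij}\nabla_{ii}\nabla_{jj}F\bigr|=\tO(n)$.
\end{enumerate}
\end{lemma}

\begin{theorem}\label{thm:key}
In both models, $n^{-1}\sum_i\E\,\nabla_{ii}^2F=\tO(n^{-1/2})$.
\end{theorem}

\begin{proof}
For orthogonal $O,O'$ we have $F(OBO',O\Lambda O')=F(B,\Lambda)$. Hence, identically in $(B,\Lambda)$,
\[
\partial_{KB}F+\nabla_{K\Lambda}F=0,\qquad \partial_{[K,B]}F+\nabla_{[K,\Lambda]}F=0.
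\]
Put $Z=E_{pp}-E_{qq}$ and $\Sigma=E_{pq}+E_{qp}$. Differentiate the first identity in $\Lambda$ in the direction $K_0$, and the second in the directions $Z$ and $\Sigma$:
\begin{gather*}
\partial_{KB}\nabla_{K_0}F+\nabla_{K\Lambda}\nabla_{K_0}F+\nabla_{KK_0}F=0,\\
\partial_{[K,B]}\nabla_Z\nabla_\Sigma F+\nabla_{[K,\Lambda]}\nabla_Z\nabla_\Sigma F+\nabla_{[K,Z]}\nabla_\Sigma F+\nabla_Z\nabla_{[K,\Sigma]}F=0.
\end{gather*}
In each line the first term has expectation $\tO(n^{-1/2})$, by Lemma \ref{lem:rotation}.

In the other terms, replace $K$ by $K_0$ and $\Lambda$ by $I$ in the directions of differentiation. Each direction changes by $\tO(n^{-1/2})$ in the norm $|\cdot|_*$, because $Pe_p=e_p-n^{-1/2}e$ and $\Lambda e=e+n^{-1/2}\sum_i(\Lambda_{ii}-1)e_i$. Now $K_0^2=-E_{pp}-E_{qq}$, $[K_0,Z]=-2\Sigma$ and $[K_0,\Sigma]=2Z$. Therefore
\[
\E\nabla_{K_0}^2F=\E(\nabla_{pp}+\nabla_{qq})F+\tO(n^{-1/2}),\qquad \E\nabla_Z^2F=\E\nabla_\Sigma^2F+\tO(n^{-1/2}).
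\]
Since $\nabla_\Sigma^2=\nabla_{K_0}^2+4\nabla_{pq}\nabla_{qp}$, we conclude that
\[
\E(\nabla_{pp}^2+\nabla_{qq}^2)F=\E\bigl(2\nabla_{pp}\nabla_{qq}+4\nabla_{pq}\nabla_{qp}+\nabla_{pp}+\nabla_{qq}\bigr)F+\tO(n^{-1/2}).
\]
Average over $p\ne q$ and apply Lemma \ref{lem:casimir}(i). The omitted terms $p=q$ contribute $\tO(n^{-1})$.
\end{proof}

\section{Comparison with the Ginibre ensemble, proof of Theorem \ref{thm:main}}\label{sec:comparison}

\subsection{From $X$ to the exponential matrix}

\begin{lemma}\label{lem:stepone}
$\E F(A,I)=\E F(Y/\sqrt n,I)+\tO(n^{-1/2})$.
\end{lemma}

\begin{proof}
For $0\le t\le1$, expand in the variables $d_i$ by \eqref{eq:cumulant}:
\[
\frac d{dt}\E F(A,\Lambda_t)=\sum_i\E\,d_i\nabla_{ii}F
=(\E d_1)\sum_i\E\nabla_{ii}F+t\operatorname{Var}(d_1)\sum_i\E\nabla_{ii}^2F+\tO(n^{-1/2}).
\]
This is $\tO(n^{-1/2})$ by \eqref{eq:d}, Lemma \ref{lem:casimir}(i) and Theorem \ref{thm:key}.

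On the second half of the path we use the identity $\E(b_j-1)g(b_j)=n^{-1}\E\,b_jg'(b_j)$ for the gamma law:
\[
\frac d{dt}\E F(A,\Lambda_{1+t})=\sum_{i,j}\E\,x_{ij}(b_j-1)\frac{\nabla_{ii}F}{a_ib_i}
=\frac1n\sum_{i,j}\E\,x_{ij}b_j\frac{\partial}{\partial b_j}\Bigl(\frac{\nabla_{ii}F}{a_ib_i}\Bigr).
\]
The derivative of $1/b_i$ contributes $\tO(n^{-1})$. Also
\[
b_j\frac{\partial(\Lambda_{1+t})_{kk}}{\partial b_j}=-\1_{j=k}(\Lambda_{1+t})_{kk}+\frac{t\,x_{kj}b_j}{a_kb_k}.
\]
The factors $a_i$, $b_i$ and $(\Lambda_{1+t})_{kk}$ are $1+\tO(n^{-1/2})$, and the entries of each of $X$ and $XX^T$ sum to $n$. So
\[
\frac d{dt}\E F(A,\Lambda_{1+t})=\frac1n\E\sum_{i,k}(tXX^T-X)_{ik}\nabla_{ii}\nabla_{kk}F+\tO(n^{-1/2}).
\]
Write $tXX^T-X=(t-1)J+(tMM^T-M)$. The first part contributes $\tO(n^{-1/2})$ by Lemma \ref{lem:casimir}(i). So does the second, by Lemma \ref{lem:casimir}(ii) and \eqref{eq:apriori}.

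Next apply \eqref{eq:scaling} and \eqref{eq:pertL} at $\eta$ and $\eta/2$, with a perturbation of norm $O_\prec(\eta n^{-1/2})$. They give
\[
L(Y'/\sqrt n,I)=L(A,\Lambda_2)+2\log\det\cD+\tO(n^{-1/2}).
\]
The term $2\log\det\cD$ drops out of $\cX$ by \eqref{eq:affine}. Hence $F(Y'/\sqrt n,I)=F(A,\Lambda_2)+\tO(n^{-1/2})$.

Finally, Theorem \ref{thm:transfer} couples $Y'$ and $Y$ so that they differ with probability $O(n^{-1/2+\omega})$. For both matrices $F=\tO(1)$, and H\"older's inequality completes the proof.
\end{proof}

\subsection{The third and fourth cumulants}
In this subsection we work in model (II). For a word $\Phi$ and an orthogonal matrix $O$, let $\Phi^O$ be obtained by replacing every letter $u$ by $Ou$. Then $\Phi^O(B,I)=\Phi(O^TBO,I)$. With $O_\theta=\exp(\theta K)$ this gives
\begin{equation}\label{eq:flow}
\frac d{d\theta}\Phi^{O_\theta}=\partial_{BK-KB}\Phi^{O_\theta}.
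\end{equation}
The function $\Phi^{O_\theta}$ is a bounded linear combination of words. So Lemma \ref{lem:rotation} yields
\begin{equation}\label{eq:finite}
\E\Phi^{O_\theta}=\E\Phi+\tO(n^{-1/2})\qquad(|\theta|\le4).
\end{equation}

The map $O_\theta$ rotates the plane spanned by $Pe_p$ and $Pe_q$ through the angle $\theta\sqrt{1-2/n}$, and fixes its orthogonal complement. In particular it fixes $e$. For $k\ne p,q$, the projection of $e_k$ on this plane is $-(Pe_p+Pe_q)/(n-2)$. Hence $O_\theta e_k-e_k$ is a combination of $e,e_p,e_q$ with coefficients $O(1/n)$. At $\theta_*=\pi/\sqrt{1-2/n}$ we have
\begin{equation}\label{eq:flip}
O_{\theta_*}e_p=-e_p+2n^{-1/2}e .
\end{equation}

\begin{lemma}\label{lem:cumulants}
In model {\rm(II)}:
\begin{enumerate}
\item[(i)] if some letter $e_p$ occurs an odd number of times in a word $\Phi$, then $\E\Phi=\tO(n^{-1/2})$;
\item[(ii)] $\E\,\partial_{12}^3F=\tO(n^{-1})$;
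\item[(iii)] $\E\,\partial_{12}^4F=\tO(n^{-1/2})$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Choose $q$ so that $e_q$ does not occur in $\Phi$. Then $\Phi^{O_{\theta_*}}=-\Phi+\tO(n^{-1/2})$. Now use \eqref{eq:finite}.

(ii) Take $\Phi=\partial_{12}^3F$ and $(p,q)=(1,3)$. By \eqref{eq:flip},
\[
\Phi^{O_{\theta_*}}=-\Phi+6n^{-1/2}\partial_{12}^2\partial_{ee_2^T}F+\tO(n^{-1}).
\]
The middle word contains $e_2$ three times, so (i) gives $\E\Phi^{O_{\theta_*}}=-\E\Phi+\tO(n^{-1})$. It remains to show that the expectation of \eqref{eq:flow} is $\tO(n^{-1})$.

Up to words with coefficients $O(1/n)$, which Lemma \ref{lem:rotation} handles, $\Phi^{O_\theta}$ is a bounded combination of words $\Psi$ containing $e_2$ exactly three times. Expand \eqref{eq:KB} by \eqref{eq:cumulant} with $m=3$. The second cumulant term vanishes as before. If $\kappa_3$ is the third cumulant of $\sqrt nV_{11}$, we get
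\[
\E\,\partial_{KB}\Psi=\frac{\kappa_3}{2n^{3/2}}\sum_{k,j}\E\,\partial_{kj}^2\partial_{KE_{kj}}\Psi+\tO(n^{-1}).
\]
The vector $Ke_k$ is a combination of $e,e_1,e_3$. So for $j\ne2$, each word in the sum contains $e_2$ an odd number of times. By (i) and $\sum_k|KE_{kj}|_*=O(1)$, the sum is $\tO(n\cdot n^{-1/2}+1)$. Thus $\E\,\partial_{KB}\Psi=\tO(n^{-1})$. The same argument, with the roles of $j$ and $k$ exchanged, applies to $BK$.

(iii) Apply \eqref{eq:finite} with $(p,q)=(2,3)$ and $\theta=\pi/4$. It gives
\[
\E\,\partial_{12}^4F=\tfrac14\E(\partial_{12}-\partial_{13})^4F+\tO(n^{-1/2}).
\]
Put $\mathcal L=n^{-1}\sum_j\partial_{1j}^2$. By (i) and permutation symmetry,
\begin{equation}\label{eq:four}
\E\,\partial_{12}^4F=3\E\,\partial_{12}^2\partial_{13}^2F+\tO(n^{-1/2})=3\E\mathcal L^2F+\tO(n^{-1/2}).
\end{equation}

Let $\Phi$ be one of $F$, $\nabla_{11}F$, $\partial_{1k}^2F$, and let $m=0,1,2$ be its order. By Lemma \ref{lem:ibp} and then (i), applied to the letter $e_1$,
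\[
\E\sum_jB_{1j}\partial_{1j}\Phi=\E\,\partial_{e_1e^T}\Phi+\E\mathcal L\Phi+\tO(n^{-1/2})=\E\mathcal L\Phi+\tO(n^{-1/2}).
\]
Let $\mathcal R=\sum_j(B_{1j}\partial_{1j}+\Lambda_{1j}\nabla_{1j})$ be the vector field that dilates the first row of $N$. Identically in $(B,\Lambda)$,
\[
\mathcal RL=2\Re(NR)_{11}=2-2\eta S_{11},
\]
and similarly at $\eta/2$. The constant $2$ drops out of $\mathcal R\cX$ by \eqref{eq:affine}. So $\mathcal RF$ and its first two derivatives in matrix entries are $\tO(\eta)$. Applying the $m$ derivatives that define $\Phi$ to $\mathcal RF$ gives $(\mathcal R+m)\Phi=\tO(\eta)$. At $\Lambda=I$ we obtain
\[
\E\mathcal L\Phi=-\E(\nabla_{11}+m)\Phi+\tO(n^{-1/2}).
\]
Use this with $m=2$ and average over $k$. Then use it with $m=1$ and $m=0$:
\[
\E\mathcal L^2F=-\E\mathcal L\nabla_{11}F-2\E\mathcal LF+\tO(n^{-1/2})=\E(\nabla_{11}^2+3\nabla_{11})F+\tO(n^{-1/2}).
\]
By permutation symmetry, Theorem \ref{thm:key} and Lemma \ref{lem:casimir}(i), this is $\tO(n^{-1/2})$. Now \eqref{eq:four} gives (iii).
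\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:comparison}]
Write $Y/\sqrt n=\sqrt nJ+V$. Let $W$ be an independent $n\times n$ matrix with i.i.d.\ $N(0,1/n)$ entries. The matrices
\[
B_\theta=\sqrt nJ+V\cos\theta+W\sin\theta,\qquad 0\le\theta\le\pi/2,
\]
belong to model (II), with uniform moment bounds. Differentiate $\E F(B_\theta,I)$ and apply \eqref{eq:cumulant} with $m=4$. The second cumulants of $V$ and $W$ cancel, which leaves
\[
\Bigl|\frac d{d\theta}\E F(B_\theta,I)\Bigr|\le C\sum_{i,j}\bigl(n^{-3/2}|\E\,\partial_{ij}^3F|+n^{-2}|\E\,\partial_{ij}^4F|\bigr)+\tO(n^{-1/2}).
\]
The terms $i=j$ contribute $\tO(n^{-1/2})$. So do the others, by Lemma \ref{lem:cumulants}. Together with Lemma \ref{lem:stepone} and the orthogonal invariance of $W$, this proves
\[
\E F(A,I)=\E F(\sqrt nE_{nn}+W,I)+\tO(n^{-1/2}).
\]

Realize $W'$ as the upper left corner of $W$, and let $G'$ and $L'$ refer to $(W',I)$. Theorem \ref{thm:iid}(i), rescaled by $\sqrt{(n-1)/n}$, and monotonicity show that the entries of $G'$ are $\tO(1)$. The last row and column of $W$ are independent of $G'$. Hence the quadratic and bilinear forms of the blocks of $G'$ in these two vectors are $\tO(1)$. For the pair $(\sqrt nE_{nn}+W,I)$, the Schur complement of $H-\ii\eta$ on the indices $n,2n$ is therefore $\sqrt n\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)+\tO(1)$. It follows that $L=L'+\log n+\tO(n^{-1/2})$, and likewise at $\eta/2$. The constant $\log n$ drops out of $\cX$.
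\end{proof}

\subsection{Removing the regularization}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix an absolute $\omega>0$ so small that the error in Theorem \ref{thm:comparison} is $O(n^{-1/4})$.

We first bound $\E\nu(z,\eta)$ for $W'$. Let $\delta_i$ be the distance from row $i$ of $W'-z$ to the span of the other rows. A unit normal to this span has real or imaginary part of norm at least $2^{-1/2}$. Hence $\P(\delta_i\le t)\le C\sqrt n\,t$. Since $((NN^*)^{-1})_{ii}=\delta_i^{-2}$, Lemma \ref{lem:sv} also holds for $W'$. Moreover $\eta S_{ii}\le\eta^2\delta_i^{-2}$, while $\eta S_{ii}(z,\eta)\le n^{-1}S_{ii}(z,1/n)\prec n^{-1}$. Therefore, for any $\eps>0$,
\[
\E\nu(z,\eta)\le\sum_i\E\min(n^{-1+\eps},\eta^2\delta_i^{-2})+O(n^{-1})=O(n^{-\omega+\eps})\qquad\text{for }W'.
\]

We transfer this bound to $A$. Comparing term by term, $L(z,\eta)-L(z,\eta/2)$ lies between two positive constant multiples of $\nu(z,\eta)$. Let $h\ge0$ be a bump function of height $O(n)$ and width of order $n^{-1/2}$ about $z_0$. Theorem \ref{thm:comparison} with $h_1=h$, $h_2=-h$ and $\Theta(x)=x$ gives
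\[
\int h(z)\,\E\nu(z,\eta)\,d^2z=O(n^{-\omega+\eps})\qquad\text{for }A.
\]
Now use \eqref{eq:dereg}, and treat the event $\sigma_{\min}\le n^{-20}$ by Lemma \ref{lem:sv} and $\nu\le n$. For both $A$ and $W'$ we obtain
\begin{equation}\label{eq:remove}
\int h(z)\,\E\bigl[L(z,\eta)-L(z,0)\bigr]\,d^2z=O(n^{-\omega/2}).
\end{equation}

Let $f\in C_c^4(\C)$ be real, and put $f_n(z)=f(\sqrt n(z-z_0))$. Take $h_1=\Delta f_n/4\pi$ and $h_2=0$, so that \eqref{eq:affine} holds. Choose $h\ge|h_1|$. Girko's identity, \eqref{eq:remove} and Theorem \ref{thm:comparison} give
\begin{equation}\label{eq:law}
\E\,\Theta\Bigl(\sum_if_n(\lambda_i)\Bigr)=\E\,\Theta\Bigl(\sum_if_n(\zeta_i)\Bigr)+O(n^{-\omega/2}).
\end{equation}
The constant depends only on $\|f\|_{C^4}$ and on the radius of the support of $f$.

Both sums in \eqref{eq:law} are $O(n)$ surely. They are $O_\prec(1)$ by Theorem \ref{thm:local}(i) and its i.i.d.\ counterpart \cite{BYY,Y}. Apply \eqref{eq:law} to a normalized multiple of the function $x^k$, smoothly cut off at $|x|=n^{\omega/4k}$. It shows that the $k$th moments of the two sums differ by $O(n^{-\omega/4})$.

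Polarization gives the same bound for joint moments. Inclusion--exclusion over coinciding indices then proves the theorem for products $f^{(1)}\otimes\dots\otimes f^{(k)}$. By homogeneity, the error is $O(n^{-\omega/4}\prod_j\|f^{(j)}\|_{C^4})$ when the supports lie in a fixed disk. Finally, write a general $f\in C_c^\infty(\C^k)$ as a product cutoff times a Fourier series on a large cube. The coefficients decay faster than any power, so the errors are summable. The theorem follows with $c=\omega/4$.
\end{proof}

\appendix

\section{Proof of Lemma \ref{lem:stability}}\label{app:stability}

Fix $0<\eps<\delta/100$. Replace $d_i$ by $d_i\1_{|d_i|\le n^{-1/2+\eps}}$. This changes nothing w.o.p.\ and preserves \eqref{eq:d}. Let $G^{(i)}$ be the resolvent after the first $i$ diagonal entries have been perturbed, so that $G^{(0)}=G$. Step $i$ adds $d_iQ_i$ to $H$, where $Q_i=-zE_{i,n+i}-\bar zE_{n+i,i}$. Thus
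\begin{equation}\label{eq:step}
G^{(i)}-G^{(i-1)}=-d_iG^{(i-1)}Q_iG^{(i-1)}+d_i^2G^{(i-1)}Q_iG^{(i)}Q_iG^{(i-1)}.
\end{equation}

Put $\vartheta=n^{4\eps}\psi=o(1)$. Let $\tau$ be the first $i$ for which $\max_{x,y\in\cV'}|G^{(i)}_{xy}-G_{xy}|>\vartheta$. For $i\le\tau$ the entries of $G^{(i-1)}$ are $O(1)$. By the resolvent identity, so are those of $G^{(i)}$.

Fix $x,y\in\cV'$, and define the deterministic numbers
\[
g_i=\vartheta^2+\sum_{k\in\{i,n+i\}}\bigl(|G_{xk}|^2+|G_{ky}|^2\bigr).
\]
By \eqref{eq:ward},
\[
\frac1n\sum_ig_i=O(\vartheta^2),\qquad \frac1n\sum_ig_i^2=O(\psi^2+\vartheta^4)=O(\psi^2).
\]
For $i\le\tau$, the $(x,y)$ entry of \eqref{eq:step} equals $(d_i-\E d_i)c_i+O(n^{-1+2\eps}g_i)$. Here $c_i=O(g_i)$ is determined by $d_1,\dots,d_{i-1}$. Azuma's inequality for the stopped martingale gives, w.o.p.,
\[
|G_{xy}^{(\tau\wedge n)}-G_{xy}|\le n^{2\eps}\psi+O(n^{2\eps}\vartheta^2)<\vartheta.
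\]
A union bound over $x,y$ shows that $\tau>n$ w.o.p. This proves the first estimate.

For $i\le\tau$, the increment of $L$ is
\[
\log|\det(I+d_iG^{(i-1)}Q_i)|=d_i\Re\tr(G^{(i-1)}Q_i)+O(d_i^2),
\]
and the trace is $O(1)$. Azuma's inequality bounds the total change by $O(n^{2\eps})$ w.o.p.

For $\nu=\frac\eta2\Im\tr G$, take the trace of \eqref{eq:step}. By \eqref{eq:ward}, the entries of $\eta(G^{(i-1)})^2$ are at most $\vartheta':=\vartheta+\max_{x\in\cV_0}\Im G_{xx}$ in modulus. So the increment of $\nu$ is $d_ic_i'+O(d_i^2\vartheta')$, with $c_i'=O(\vartheta')$ determined by $d_1,\dots,d_{i-1}$. The total change is $O(n^{2\eps}\vartheta')$ w.o.p. Since $\eps$ is arbitrarily small, the lemma follows. \qed

\section{Proof of Lemma \ref{lem:casimir}}\label{app:casimir}

Let $\ell$ be the first order Taylor polynomial of $2nU$ at $z_0$, and put $u_r(z)=L(z,\eta/r)-\ell(z)$. By \eqref{eq:below}, $\sup|u_r|=\tO(1)$ on any disk of radius $O(n^{-1/2})$ about $z_0$. We use the chain rule $\nabla\nabla'F=\Theta'\,\nabla\nabla'\cX+\Theta''\,\nabla\cX\,\nabla'\cX$ and the variations
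\begin{equation}\label{eq:var}
\delta L=2\Re\tr(R\,\delta N),\qquad \delta R=-R\,\delta N\,R+S'\,\delta N^*S.
\end{equation}
All entries of $R,S,S'$ are $\tO(1)$, simultaneously in $z$. Since $B$ and $\Lambda$ are real, $R(\bar z)=\overline{R(z)}$ and $S(\bar z)=S(z)^T$.

\subsection{Dilations}
By \eqref{eq:affine}, for real $s$ near $1$,
\[
\cX(B,s\Lambda)=\sum_r\int h_r(z)u_r(sz)\,d^2z=\sum_r\int s^{-2}h_r(z/s)u_r(z)\,d^2z.
\]
Differentiating at $s=1$ gives $\nabla_\Lambda\cX=\tO(n^{1/2})$ and $\nabla_\Lambda^2\cX=\tO(n)$. The same bounds follow for $F$. As $|\Lambda-I|_*=\tO(n^{1/2})$ and $|I|_*\le n$, we get $\nabla_IF=\tO(n^{1/2})$ and $\nabla_I^2F=\tO(n^{3/2})$. These are the first two claims in (i).

\subsection{The Casimir operator}
By \eqref{eq:var},
\begin{align}
\nabla_{ij}L(z)&=-zR(z)_{ji}-\bar zR(\bar z)_{ji},\label{eq:first}\\
\sum_{i,j}\nabla_{ji}\nabla_{ij}L(z)&=-2\Re\bigl[(z\tr R(z))^2\bigr]+2|z|^2\tr\bigl(S(\bar z)S'(z)\bigr).\label{eq:second}
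\end{align}
Let subscripts $1,2$ denote evaluation at $(w_1,\eta_1)$ and $(w_2,\eta_2)$, where $\eta_1,\eta_2\in\{\eta,\eta/2\}$. We have $N_2-N_1=(w_1-w_2)\Lambda$. The relations $NR=I-\eta S$, $RN=I-\eta S'$ and $SN=NS'=\eta R^*$ give
\begin{align*}
(w_1-w_2)R_1\Lambda R_2&=R_1-R_2-\eta_2R_1S_2+\eta_1S_1'R_2,\\
(w_1-w_2)S_2\Lambda S_1'&=\eta_2R_2^*S_1'-\eta_1S_2R_1^*.
\end{align*}
The right sides have trace $\tO(n)$, by the entry bounds. Replacing $\Lambda$ by $I$ in $\tr R_1\Lambda R_2$ or $\tr S_2\Lambda S_1'$ costs $\tO(n^{3/2})$. Hence
\begin{equation}\label{eq:two}
n^{-2}\bigl(|\tr R_1R_2|+|\tr S_2S_1'|\bigr)=\tO\Bigl(n^{-1/2}+\min\Bigl(1,\frac1{n|w_1-w_2|}\Bigr)\Bigr).
\end{equation}

By \eqref{eq:first}, $\sum_{i,j}\nabla_{ij}\cX\,\nabla_{ji}\cX$ is a finite sum of integrals of $w_1w_2\tr R_1R_2$ against $h_r(z_1)h_{r'}(z_2)$, with $w_k\in\{z_k,\bar z_k\}$. The minimum in \eqref{eq:two} has average $O(n^{-1/2})$ when $w_1$ ranges over a disk of radius of order $n^{-1/2}$. So this sum is $\tO(n^{3/2})$.

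For the last term of \eqref{eq:second}, take $w_1=z$ and $w_2=\bar z$. The minimum then has average $O(n^{-1/2}\log n)$. So this term contributes $\tO(n^{3/2})$ to $\sum_{i,j}\nabla_{ji}\nabla_{ij}\cX$.

It remains to treat $(z\tr R)^2$. By the Cauchy--Binet formula, $\det(NN^*+\eta^2)$ is a sum of squared moduli of polynomials in $z$. Hence $u_r$ is smooth and subharmonic. Let $\chi$ be a cutoff on scale $n^{-1/2}$ that equals $1$ on the support of $h_r$. Let $\kappa$ be the supremum of $|u_r|$ on the support of $\chi$. Integrating $\chi^2(u_r+\kappa)\Delta u_r\ge0$ by parts gives Caccioppoli's inequality
\[
\int\chi^2|\grad u_r|^2\le4\int(u_r+\kappa)^2|\grad\chi|^2=\tO(1).
\]
By Cauchy--Schwarz, $\int|h_r||\grad u_r|=\tO(n^{1/2})$.

Now $\tr(R\Lambda)=-\partial L/\partial z$, and $c_0:=-n^{-1}\partial\ell/\partial z$ is a bounded constant that does not depend on $r$. Therefore
\[
\int|h_r(z)|\,\bigl|n^{-1}\tr R(z,\eta/r)-c_0\bigr|\,d^2z=\tO(n^{-1/2}).
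\]
Since $n^{-1}\tr R=\tO(1)$, we may replace $(zn^{-1}\tr R)^2$ by $(z_0c_0)^2$ in the integral against $h_r$, with error $\tO(n^{-1/2})$. This constant drops out by \eqref{eq:affine}. The third claim in (i) follows.

\subsection{The diagonal Hessian}
Let $\|Q\|\le1$. The vector $(\nabla_{ii}\cX)_i$ has squared norm $\tO(n)$, which bounds the term containing $\Theta''$. By \eqref{eq:var},
\[
\nabla_{jj}\nabla_{ii}L=-2\Re(z^2R_{ij}R_{ji})+2|z|^2\Re(S'_{ij}S_{ji}).
\]
Let $|G|=(H^2+\eta^2)^{-1/2}$ and $\gamma=\max_{x\in\cV_0}|G|_{xx}$. By the spectral decomposition of $H$, each of the four factors on the right has the form $\sum_k\varphi_i(k)\varphi'_j(k)$ with $|\varphi_i|^2,|\varphi_j'|^2\le\gamma$. Taking tensor products, each of the two products has the same form, with $|\varphi_i|,|\varphi'_j|\le\gamma$. For such vectors,
\[
\Bigl|\sum_{i,j,k}Q_{ij}\varphi_i(k)\varphi'_j(k)\Bigr|\le\Bigl(\sum_i|\varphi_i|^2\Bigr)^{1/2}\Bigl(\sum_j|\varphi'_j|^2\Bigr)^{1/2}\le n\gamma^2.
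\]
Finally, a dyadic decomposition of the spectrum and \eqref{eq:below} give
\[
|G|_{xx}\le1+C\sum_{m\ge0:\ 2^m\eta\le1}\Im G_{xx}(z,2^m\eta)=\tO(1).
\]
The same bounds hold at $\eta/2$. Integrating against $h_r$ proves (ii). \qed

\end{document}
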